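\documentclass[letterpaper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\allowdisplaybreaks[2]

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\CC}{\mathcal C}
\newcommand{\N}{\mathcal N}
\newcommand{\K}{\mathcal K}
\newcommand{\ka}{\kappa}
\newcommand{\vk}{\varkappa}
\newcommand{\ld}{\lambda}
\newcommand{\Ld}{\Lambda}
\newcommand{\ta}{\theta}
\newcommand{\s}{\sigma}
\newcommand{\eps}{\varepsilon}
\newcommand{\dx}{\partial_x}
\newcommand{\dt}{\partial_t}
\newcommand{\ft}{\widehat}
\newcommand{\wt}{\widetilde}
\newcommand{\les}{\lesssim}
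\newcommand{\jb}[1]{\langle #1\rangle}
\DeclareMathOperator{\Var}{Var}

\begin{document}

\title[Gaussian measures for KdV below $H^{-1}$]
{Global dynamics and transport of Gaussian measures for the periodic Korteweg--de Vries equation below $H^{-1}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the Korteweg--de Vries equation on the circle with Gaussian initial data of covariance $(1-\partial_x^2)^{-s}$, $-\frac34<s<0$. For $s\le-\frac12$ these data lie outside $H^{-1}$, the largest Sobolev space in which the equation is well-posed. We construct a global flow for almost every datum. This reaches every regularity above $-\frac54$, the value at which the second Picard iterate ceases to exist. The Gaussian measure is quasi-invariant under the flow, with an explicit Radon--Nikodym derivative, and is equivalent to an invariant probability measure. As in the work of Debussche--Tsutsumi and Forlano--Seong, the density is the exponential of an increment of the $H^s$-energy. We compute this increment from the conservation laws of the Gardner transform and control it through their convexity.
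\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Main results}
This paper concerns the Korteweg--de Vries equation (KdV)
\begin{equation}\label{KdV}
\dt q=-q'''+6qq'
\end{equation}
for a real-valued function $q$ of mean zero on $\T=\R/(2\pi\Z)$. The initial datum is sampled from the Gaussian measure $\mu_s$, formally $Z^{-1}e^{-\frac12\|q\|_{H^s}^2}dq$. This is the law of
\[
q(x)=\sum_{n\ne0}\frac{g_n}{\jb n^{s}}e^{inx},\qquad \jb n=(1+n^2)^{\frac12},
\]
where $(g_n)_{n\ge1}$ are independent complex Gaussians with $\E|g_n|^2=1$ and $g_{-n}=\overline{g_n}$. A sample belongs to $H^\s$ if and only if $\s<s-\frac12$. The case $s=0$ is white noise.

The deterministic theory of \eqref{KdV} in Sobolev spaces is complete. After the works \cite{Bo93,KPV,CKSTT}, Kappeler and Topalov \cite{KT} proved that the flow on smooth functions extends to a jointly continuous flow
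\[
\Phi:\R\times H_0^{-1}(\T)\to H_0^{-1}(\T),
\]
where the subscript indicates mean zero. Killip and Vi\c san \cite{KV} gave a second proof. Molinet \cite{Mol} showed that there is no continuous extension to $H^\s$ for any $\s<-1$.

Thus $\Phi_t$ is defined $\mu_s$-almost everywhere exactly when $s>-\frac12$, and the probabilistic theory has remained inside this range. Invariant measures equivalent to $\mu_s$, or to its restriction to a ball, are known for positive integers $s$ \cite{Bo94,Zh}, and white noise is invariant \cite{QV,Oh09}. Oh \cite{Oh11} studied local well-posedness for random data slightly rougher than white noise. The closest result to ours is that of Chapouto and Forlano \cite{CF}. They built invariant measures for the modified KdV equation from the conservation laws of \cite{KVZ}, and mapped them by the Miura transform to invariant measures for KdV that are rougher than white noise. These measures live in $H^{-1}$. Kappeler and Molnar \cite{KM} solved the renormalized modified KdV equation in Fourier--Lebesgue spaces below $L^2$, but the Miura transform is not defined on those spaces. As far as we know, no dynamics for \eqref{KdV} has been constructed for $\mu_s$-typical data when $s\le-\frac12$, even locally in time.

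We construct it, globally in time, for all $s>-\frac34$. Solutions are obtained as limits of solutions with regularized data. For $-1<s<0$,
\begin{equation}\label{beta}
\jb n^{2s}=\int_1^\infty\frac{\beta(k)}{n^2+k^2}\,dk,
\qquad \beta(k):=\tfrac2\pi\sin(\pi|s|)\,k(k^2-1)^s .
\end{equation}
For $K\ge2$ we set
\begin{equation}\label{aK}
a_K(n):=\int_1^K\frac{\beta(k)}{n^2+k^2}\,dk+c_K,\qquad c_K:=\int_K^\infty\frac{\beta(k)}{k^2}\,dk,
\end{equation}
and we define $q^K$ by $\ft{q^K}(n)=\chi_K(n)\ft q(n)$, where $\chi_K(n):=\jb n^s a_K(n)^{-1/2}$. Then $0<\chi_K\le1$ and $\chi_K\to1$ pointwise. The function $q^K$ is as regular as white noise, so $\Phi_t(q^K)$ is defined.

\begin{theorem}\label{THM:1}
Let $-\frac34<s<0$ and $\s<s-\frac12$. There is a measurable map $q\mapsto(S_tq)_{t\in\R}\in C(\R;H^\s)$, defined for $\mu_s$-almost every $q$, with the following properties.

\noindent\textup{(i)} For every $T>0$, $\Phi_t(q^K)\to S_tq$ in $C([-T,T];H^\s)$, in probability, as $K\to\infty$.

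\noindent\textup{(ii)} For every $t\in\R$, the measures $(S_t)_*\mu_s$ and $\mu_s$ are mutually absolutely continuous.

\noindent\textup{(iii)} For all $t,\tau\in\R$, $S_0q=q$ and $S_{t+\tau}q=S_tS_\tau q$ almost surely.
\end{theorem}

The equation is not renormalized. If $s>-\frac12$, then $q^K\to q$ in $H^{-1}$ and $S_t=\Phi_t$.

\begin{remark}[The threshold]
Let $\pi_N$ be the projection onto the frequencies $|n|\le N$. The $j$-th Fourier coefficient of the second Picard iterate of \eqref{KdV} with datum $\pi_Nq$ has variance comparable to
\[
\sum_{0<|n|,|j-n|\le N}\frac{\sin^2\big(\frac32tjn(j-n)\big)}{n^2(j-n)^2}\jb n^{-2s}\jb{j-n}^{-2s}.
\]
For $j\neq0$, the integral of this sum over a time interval is bounded in $N$ if and only if $s>-\frac34$. Theorem \ref{THM:1} therefore goes all the way down to the point where the first nonlinear correction stops making sense. We do not prove that the full solutions diverge when $s\le-\frac34$.
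\end{remark}

\subsection{The Radon--Nikodym derivative of the transported measure}
The study of quasi-invariance for Hamiltonian PDEs began with Tzvetkov \cite{Tz}; see \cite{PTV,CT,ST,TV} for later developments, and \cite{FT} for its use in constructing global solutions. Our density formula resembles the one given by the method of Debussche and Tsutsumi \cite{DT}, in the form developed by Forlano and Seong \cite{FS}. By Liouville's theorem, the density of the transported measure should be
\begin{equation}\label{formal}
\exp\Big(-\tfrac12\big(\|S_{-t}q\|_{H^s}^2-\|q\|_{H^s}^2\big)\Big).
\end{equation}
Both norms are infinite. In \cite{FS} their difference is shown to be finite by an integration by parts in time, which produces a boundary term and a remainder. One then proves that the densities of approximating problems are uniformly integrable and passes to the limit.

For KdV with $s<0$, one integration by parts is not enough, but integrability allows us to sum all of them. For $\ka\ne0$, let $w_\ka$ be the mean-zero solution of the Gardner equation \cite{MGK}
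\begin{equation}\label{Gardner}
w_\ka'+\ka w_\ka+\Pi(w_\ka^2)=q .
\end{equation}
Here $\Pi$ removes the mean, and $\int$ without limits will denote the mean over $\T$. The quantity $\Ld_\ka:=\int w_\ka^2$ is conserved. We subtract its quadratic part:
\begin{equation}\label{U}
p_\ka:=(\dx+\ka)^{-1}q,\qquad U_\ka:=\Ld_\ka-\int p_\ka^2=\Ld_\ka-\sum_{n\ne0}\frac{|\ft q(n)|^2}{n^2+\ka^2}.
\end{equation}
By \eqref{beta}, $\|q\|_{H^s}^2+\int_1^\infty\beta(k) U_k\,dk$ is formally conserved. The exponent in \eqref{formal} is thus a pure boundary term.

When $s\le-\frac12$, $\Ld_\ka$ is infinite almost surely. However, $U_\ka(\pi_Nq)$ converges in probability (Section \ref{SEC:G}), and we denote the limit by $U_\ka(q)$.

\begin{theorem}\label{THM:2}
Let $-\frac34<s<0$. The integral
\[
R(q):=\frac12\int_1^\infty\beta(k)\big(U_k(q)-\E_{\mu_s}U_k\big)\,dk
\]
converges in $L^2(\mu_s)$, and $e^{-R}\in L^1(\mu_s)$. The probability measure $d\rho_s=Z^{-1}e^{-R}d\mu_s$ is invariant under $S_t$, and
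\begin{equation}\label{density}
\frac{d(S_t)_*\mu_s}{d\mu_s}(q)=\exp\big(R(S_{-t}q)-R(q)\big).
\end{equation}
\end{theorem}

The cubic part of $R$ has the multiplier $\sum_jn_j\jb{n_j}^{2s}/\sum_jn_j^3$ on $n_1+n_2+n_3=0$. It is the analogue of the ratio of the energy symbol to the phase function on which \cite{FS} is built. Unlike in \cite{FS}, however, $R$ is not bounded on Sobolev balls, and there is no local theory to start from.

Our main observation is that $\Ld_\ka$ is a \emph{convex} function of $q$. We switch on the nonlinear terms $U_k$ one value of $k$ at a time, starting from $k=1$. At stage $\ka$, the terms with $k<\ka$ are convex, and those with $k>\ka$ still form a Gaussian weight. That weight gives a Poincar\'e inequality of exactly the strength needed to show that switching on $U_\ka$ has a small effect.

We next describe the equation solved by $S_tq$, and a characterization of $S_t$ that does not involve $\chi_K$. For $\ka\ge1$, put
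\begin{equation}\label{uhr}
u_\ka:=\frac{w_\ka+w_{-\ka}}2,\qquad h_\ka:=1+\frac{w_\ka-w_{-\ka}}\ka,\qquad r_\ka:=\frac{h_\ka^{-1}}{\int h_\ka^{-1}} .
\end{equation}
For smooth solutions, \eqref{KdV} is equivalent to $\dt h_\ka=\dx\K_\ka$, where
\begin{equation}\label{Kdef}
\K_\ka:=-h_\ka''+6h_\ka\Pi(u_\ka^2)+\tfrac12\ka^2h_\ka^3-\tfrac32\ka^2h_\ka\int h_\ka^2 .
\end{equation}
Like $U_\ka$, the functionals $h_\ka$ and $\K_\ka$ extend to $\mu_s$-almost every $q$. Let $\Phi^\ka_t$ be the flow of
\begin{equation}\label{Hk}
\dt q=\ka^2q'+\tfrac12\ka^4r_\ka' .
\end{equation}
This flow commutes with KdV and approximates it as $\ka\to\infty$.

\begin{proposition}\label{PROP:char}
Let $-\frac34<s<0$ and $t\in\R$.

\noindent\textup{(i)} For every $\ka\ge1$, almost surely,
$h_\ka(S_tq)=h_\ka(q)+\dx\int_0^t\K_\ka(S_\tau q)\,d\tau$ in $H^{-3}$.

\noindent\textup{(ii)} For every $\eps>0$,
$\displaystyle\lim_{\ka\to\infty}\limsup_{N\to\infty}\mu_s\big(\|\Phi_t^\ka(\pi_Nq)-S_tq\|_{H^{-3}}>\eps\big)=0$.
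\end{proposition}

\begin{remark}
By the continuity of $\Phi$ on $H^{-1}_0$, $S_tq$ is also the limit of the smooth solutions $\Phi_t(\pi_{N}q^K)$, provided $N=N(K)$ grows fast enough. We do not prove that $\Phi_t(\pi_Nq)$ converges. Our proof needs approximate data whose law is comparable to an invariant measure, and this dictates the choice \eqref{aK}.
\end{remark}

\begin{remark}
Several ingredients come from earlier work. Recovering Sobolev norms by integrating conservation laws over a spectral parameter is an idea of \cite{KVZ,KoT}. The method of commuting flows, and the use of the reciprocal diagonal Green's function (a multiple of $h_\ka$) as the unknown, are due to \cite{KV}. They were combined with an invariant measure in \cite{KMV}. Our flows differ from those of \cite{KV} in that we fix the Floquet exponent rather than the energy. The convexity of $\Ld_\ka$ is an instance of the classical convexity of principal eigenvalues; see \cite{DV}. The splitting of $w_\ka$ into $p_\ka$ and a smoother remainder follows \cite{DPD}.
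\end{remark}

\subsection{Organization of the paper}
Section \ref{SEC:not} fixes notation and collects the facts we need on the Gardner transform, the commuting flows and log-concave measures. In Section \ref{SEC:main} we deduce the main results from four propositions. Section \ref{SEC:G} estimates the Gardner transform of rough data. The first proposition, on the uniform integrability of the densities, is proved in Section \ref{SEC:UI}, and the other three in Section \ref{SEC:flow}.

\section{Notations and preliminary results}\label{SEC:not}

\subsection{Notations}
We fix $s\in(-\frac34,0)$ and write
\[
s=-\tfrac34+4\ta,\qquad 0<\ta<\tfrac3{16}.
\]
The letter $m\in[2,\infty)$ denotes an arbitrary moment exponent. Implicit constants may depend on $s$, $m$, and on fixed times and regularity indices. They do not depend on $K$ or $\ka$ unless indicated. Gradients are taken with respect to the pairing $\int fg$. In addition to \eqref{U} and \eqref{uhr}, we use
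\begin{gather*}
v_\ka:=\tfrac\ka2+w_\ka,\qquad E_\ka:=\tfrac{\ka^2}4+\Ld_\ka,\qquad y_\ka:=w_\ka-p_\ka,\qquad f_\ka:=h_\ka-1,\\
\ell_\ka:=\frac{p_\ka-p_{-\ka}}\ka=2(\ka^2-\dx^2)^{-1}q,\qquad
p^\sharp_\ka:=\frac{p_\ka+p_{-\ka}}2=-\frac{\ell_\ka'}2,\qquad y_\ka^\sharp:=\frac{y_\ka+y_{-\ka}}2 .
\end{gather*}
Thus $u_\ka=p_\ka^\sharp+y_\ka^\sharp$, and \eqref{Gardner} is the Riccati equation
\begin{equation}\label{Ric}
v_\ka'+v_\ka^2=q+E_\ka .
\end{equation}

\subsection{Function spaces}
Let $\CC^\alpha=B^\alpha_{\infty,\infty}$. For $\ka\ge1$, we view $f$ as a periodic distribution on $\R$ and set
\[
\|f\|_{\alpha,\ka}:=\|f(\cdot/\ka)\|_{\CC^\alpha(\R)},\qquad\|f\|_\alpha:=\|f\|_{\alpha,1}.
\]
The following estimates are standard \cite{BCD} and uniform in $\ka\geq1$:
\begin{align}
&\|fg\|_{\alpha,\ka}\les\|f\|_{\alpha,\ka}\|g\|_{\alpha',\ka}\qquad(0\ne\alpha\le\alpha',\ \alpha+\alpha'>0),\label{B1}\\
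&\ka\|(\dx\pm\ka)^{-1}f\|_{\alpha+1,\ka}\les\|f\|_{\alpha,\ka},\qquad
\|(\dx\pm\ka)^{-1}f\|_{\alpha+1}\les\|f\|_\alpha,\label{B2}\\
&\|f\|_{-\alpha,\ka}\les\ka^{\alpha}\|f\|_{-\alpha},\qquad
\|f\|_{\alpha,\ka}\les\|f\|_\alpha\les\ka^\alpha\|f\|_{\alpha,\ka}\qquad(\alpha>0).\label{B3}
\end{align}
Moreover $|\int f|\les\|f\|_{\alpha,\ka}$ and $\|f\|_{\alpha+1,\ka}\sim\|f\|_{\alpha,\ka}+\ka^{-1}\|f'\|_{\alpha,\ka}$.

We measure the size of $q$, and the distance between $q$ and $\wt q$, by
\begin{align*}
\N_\ka(q)&:=\ka^{-1}\|p_\ka\|_{-\frac14,\ka}+\ka^{-1}\|\Pi(p_\ka^2)\|_{-\frac12,\ka}^{1/2},\qquad M(q):=\N_1(q),\\
d(q,\wt q)&:=\|p_1-\wt p_1\|_{-\frac14}+\|\Pi(p_1^2)-\Pi(\wt p_1^{\,2})\|_{-\frac12}.
\end{align*}
These are finite on $H_0^{-2/3}$, a space that carries white noise. On this space we also have $y_{\pm\ka}\in\CC^{1/2}$. The mean of $p_\ka^2$, which diverges below $H^{-1}$, does not appear in $\N_\ka$ or $d$.

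\subsection{The Gardner transform}
Part (i) of the next lemma is essentially contained in \cite{Kor,KT05}.

\begin{lemma}\label{LEM:G}
\textup{(i)} For $\ka\ne0$ and $q\in H_0^{-1}$, equation \eqref{Gardner} has a unique solution $w_\ka\in L_0^2$. It depends smoothly on $(\ka,q)$, and
\[
\Ld_\ka\les\|q\|_{H^{-1}}^2+\|q\|_{H^{-1}}^4,\qquad\|q\|_{H^{-1}}\les_\ka\Ld_\ka^{1/2}+\Ld_\ka .
\]
\textup{(ii)} Let $\ka>0$. Then $\Ld_{-\ka}=\Ld_\ka$. The functions $h_\ka,r_\ka\in H^1$ are positive and depend smoothly on $q$, and $\|r_\ka\|_{H^1}$ is bounded by a polynomial in $\|q\|_{H^{-1}}$. Moreover,
\begin{equation}\label{ids}
h_\ka'=-2u_\ka h_\ka,\qquad q+E_\ka=u_\ka'+u_\ka^2+\tfrac14\ka^2h_\ka^2 .
\end{equation}
\textup{(iii)} $\Ld_\ka$ is convex on $H_0^{-1}$, and $\nabla\Ld_\ka=1-r_\ka$.

\noindent\textup{(iv)} If $0<|k|<\ld$, then $E_k<E_\ld$ and $v_{-\ld}\le v_k\le v_\ld$.
\end{lemma}

\begin{proof}
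(i) The reflection $w(x)\mapsto-w(-x)$, $q(x)\mapsto q(-x)$ reverses the sign of $\ka$, so we take $\ka>0$. Given $w\in L_0^2$, define $q$, $v$ and $E$ by \eqref{Gardner} and \eqref{Ric}. Let
\[
\wt r(x):=c\int_0^\infty\exp\Big(-2\int_x^{x+y}v(x')\,dx'\Big)dy,
\]
with $c>0$ chosen so that $\int\wt r=1$. Then $\wt r\in H^1$ is positive, and
\begin{equation}\label{adj}
-\wt r'+2v\wt r=c .
\end{equation}
Dividing by $\wt r$ and averaging gives $c=\ka/\int\wt r^{-1}\le\ka$. Write $\wt r=\psi^2$ and pair \eqref{Ric} with $\wt r$. This gives
\[
E=\frac{c\ka}4-\int(\psi')^2-\int q\psi^2 .
\]
Since $|\int q\psi^2|\les\|q\|_{H^{-1}}(1+\|\psi'\|_{L^2}^{1/2})\|\psi'\|_{L^2}$, the first bound in (i) follows. The second is immediate from \eqref{Gardner}.

The embedding $L^1\subset H^{-1}$ is compact. Together with the first bound, this shows that the map $w\mapsto q$ from $L_0^2$ to $H_0^{-1}$ is proper. It also shows that the derivative $z\mapsto\Pi(z'+2vz)$ is Fredholm of index zero. The derivative is injective, because
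\begin{equation}\label{uniq}
z'+bz=\text{const and }\textstyle\int z=0\quad\Longrightarrow\quad z=0 .
\end{equation}
Indeed, if $B'=b$ on $\R$, then $e^Bz$ is monotone, and it vanishes at two points $x_0$ and $x_0+2\pi$. A proper local diffeomorphism between Banach spaces is a diffeomorphism. Smoothness in $(\ka,q)$ follows from the implicit function theorem.

(ii) By \eqref{adj}, $v_\ka-c/\wt r$ solves \eqref{Ric} and has mean $-\ka/2$, so it equals $v_{-\ka}$. Hence $E_{-\ka}=E_\ka$, $\ka h_\ka=c/\wt r$ and $r_\ka=\wt r$. Subtracting and adding the equations for $v_{\pm\ka}=u_\ka\pm\frac\ka2h_\ka$ gives \eqref{ids}, and with it the smooth dependence in $H^1$. Finally, $(\log r_\ka)'=2u_\ka$ and $\int r_\ka=1$, so $\|r_\ka\|_{L^\infty}\les(1+\|u_\ka\|_{L^2})^2$.

(iii) Along a line in $H_0^{-1}$ with direction $\dot q$, we have
\[
\dot w'+2v\dot w=\dot q+\dot\Ld_\ka,\qquad\ddot w'+2v\ddot w+2\dot w^2=\ddot\Ld_\ka .
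\]
We pair these with $r_\ka$ and use \eqref{adj} and $\int\dot w=\int\ddot w=0$. The result is
\[
\dot\Ld_\ka=-\int r_\ka\dot q,\qquad\ddot\Ld_\ka=2\int r_\ka\dot w^2\ge0 .
\]

(iv) Differentiating \eqref{Ric} in $\ka>0$ and pairing with $r_\ka$ gives $\partial_\ka E_\ka=c/2>0$. The function $z=v_\ld-v_k$ is a periodic solution of $z'+bz=E_\ld-E_k>0$, where $b=v_\ld+v_k$ has positive mean. It is therefore positive. For $z=v_k-v_{-\ld}$, both the right-hand side and the mean of $b$ are negative, and again $z>0$.
\end{proof}

\subsection{Commuting flows}
For an even weight $a(n)\ge c>0$, let $\gamma_a$ be the centered Gaussian measure on $H_0^{-2/3}$ under which the $\ft q(n)$, $n\ge1$, are independent complex Gaussians of variance $1/a(n)$. For constant $a=c$, this is white noise of variance $1/c$. We use the following known result: \emph{for every $c>0$, the measure $\gamma_c$ is invariant under $\Phi_t$}. See \cite{QV,Oh09}, and \cite{OQS} for the formulation with arbitrary variance.

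\begin{lemma}\label{LEM:flow}
Let $\ka\ge1$. Equation \eqref{Hk} defines a jointly continuous global flow $\Phi^\ka$ on $H^{-1}_0$, which preserves $H_0^{-2/3}$ and every $\gamma_c$. The flows $\Phi$ and $\Phi^\ka$ commute and conserve every $\Ld_k$, $k\geq 1$. For $q\in H_0^{-1}$,
\begin{equation}\label{heq}
h_\ka(\Phi_tq)-h_\ka(q)=\dx\int_0^t\K_\ka(\Phi_\tau q)\,d\tau .
\end{equation}
If $1\le\vk<\ka$, then
\begin{equation}\label{diff}
h_\vk(\Phi_tq)-h_\vk(\Phi_t^\ka q)=\dx\int_0^t(\varphi\, h_\vk)\big(\Phi_\tau\Phi^\ka_{t-\tau}q\big)\,d\tau,
\end{equation}
where
\begin{equation}\label{phi}
\varphi:=2q-4\Ld_\ka+\ka^2\,\frac{r_\ka-1+e^2}{1+e},\qquad e:=\frac{4(\Ld_\ka-E_\vk)}{\ka^2}>-1 .
\end{equation}
\end{lemma}

\begin{proof}
The term $\ka^2q'$ generates translations, so it suffices to study the flow of $r_\ka'=-\dx\nabla\Ld_\ka$. This vector field is smooth from $H_0^{-1}$ to $L_0^2$ and bounded on bounded sets. It conserves $\Ld_\ka$, which controls the $H^{-1}$-norm. Hence the flow is global and preserves $H_0^{-2/3}$. It also preserves $C^\infty$, since $r_\ka'$ is one derivative smoother than $q$.

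The truncated equation $\dt q=\pi_N\dx r_\ka(\pi_Nq)$ is Hamiltonian on the range of $\pi_N$. It conserves $\int(\pi_Nq)^2$, because $\Ld_\ka$ is translation invariant. It therefore preserves $\gamma_c$. The vector field is locally Lipschitz, so the truncated flows converge in $H^{-1}$ as $N\to\infty$, and $\gamma_c$ is invariant under $\Phi^\ka$.

Now let $q$ and $\psi$ be smooth, and put
\[
L_k\psi:=-\tfrac12\psi'''+2(q+E_k)\psi'+q'\psi .
\]
By \eqref{Ric}, the mean-zero function $z=(\psi v_{\pm k}-\frac12\psi')'$ satisfies $z'+2v_{\pm k}z=L_k\psi$. Suppose that $L_k\psi$ has mean zero. It follows that, in the direction $L_k\psi$, the derivative of $\Ld_k$ vanishes and the derivative of $h_k$ is $(\psi h_k)'$. We have
\[
L_k(2q-4E_k)=-q'''+6qq',\qquad L_k1=q',\qquad L_kr_\ka=2(E_k-E_\ka)r_\ka' .
\]
The last identity holds because $L_\ka r_\ka=0$ by \eqref{adj}. This proves the conservation laws. In particular, the Hamiltonians of \eqref{KdV} and \eqref{Hk} Poisson commute, so their flows commute on smooth data, as in \cite{KV}.

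By \eqref{ids}, $(2q-4E_\ka)h_\ka=\K_\ka$, which gives \eqref{heq}. The difference of the vector fields in \eqref{KdV} and \eqref{Hk} is $L_\vk\varphi$, with
\[
\varphi=2q-4E_\vk-\ka^2+\frac{\ka^4r_\ka}{4(E_\ka-E_\vk)} .
\]
Since $4(E_\ka-E_\vk)=\ka^2(1+e)$, this is \eqref{phi}, and \eqref{diff} follows. All these statements extend to $H_0^{-1}$ by continuity.
\end{proof}

\subsection{Log-concave measures}
\begin{lemma}\label{LEM:LC}
Let $V:H_0^{-1}\to[0,\infty)$ be convex and continuous, and let $d\nu=Z^{-1}e^{-V}d\gamma_a$.

\noindent\textup{(i)} If $F\in C^1(H_0^{-1})$, and $F$ and $\|\nabla F\|_{L^2}$ grow at most polynomially, then
\[
\|F-\E_\nu F\|_{L^m(\nu)}\le C_m\Big\|\Big(\sum_{n\ne0}a(n)^{-1}|\ft{\nabla F}(n)|^2\Big)^{\frac12}\Big\|_{L^m(\nu)} .
\]
\textup{(ii)} If $P$ is a polynomial of degree at most two in finitely many Fourier coefficients and $\nu(|P|\le A)\ge\frac12$, then $\|P\|_{L^m(\nu)}\le C_mA$.

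The constants $C_m$ depend only on $m$.
\end{lemma}

\begin{proof}
In finite dimensions, $\nu$ is the image of $\gamma_a$ under a map that is $1$-Lipschitz for the Cameron--Martin norm \cite{Caf}. So (i) follows from the Gaussian Poincar\'e inequality in $L^m$ \cite{Pis}. For the general case, apply this to $V\circ\pi_N$ and $F\circ\pi_N$ and use dominated convergence.

The finite-dimensional marginals of $\nu$ are log-concave. For log-concave measures, the Carbery--Wright inequality \cite{CW} states that $\nu(|P|\le\eps\|P\|_{L^m(\nu)})\le C_m\eps^{1/2}$, in any dimension. This gives (ii).
\end{proof}

\begin{definition}\label{DEF:reg}
Let $\ka\ge1$ and $\s_n=(\ka+|n|)^{-s}$. A probability measure $\nu$ is \emph{$\ka$-regular} if, for every $m$ and all finitely supported coefficients,
\begin{align}
\Big\|\sum_nc_n\ft q(n)\Big\|_{L^m(\nu)}^2&\les\sum_n|c_n|^2\s_n^2,\label{L}\\
\Big\|\sum_{n_1+n_2\ne0}c_{n_1n_2}\ft q(n_1)\ft q(n_2)\Big\|_{L^m(\nu)}^2&\les\sum_{n_1,n_2}|c_{n_1n_2}|^2\s_{n_1}^2\s_{n_2}^2 .\label{Q}
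\end{align}
For a family of measures, the constants are required to be uniform.
\end{definition}

Since $s<0$, a $1$-regular measure is $\ka$-regular for every $\ka\ge1$. By Gaussian hypercontractivity, $\mu_s$ is $1$-regular. So is the law $\mu^K:=\gamma_{a_K}$ of $q^K$.

\section{Proof of the main results}\label{SEC:main}

By Lemma \ref{LEM:flow}, the probability measure
\begin{equation}\label{rhoK}
d\rho^K:=Z_K^{-1}\exp\Big(-\frac12\int_1^K\beta(k)\Ld_k\,dk\Big)d\gamma_{c_K}
\end{equation}
is invariant under $\Phi_t$ and under every $\Phi_t^\ka$. It is equivalent to $\mu^K$. We regard its density as a random variable under $\mu_s$ by setting
\[
D_K(q):=\frac{d\rho^K}{d\mu^K}(q^K).
\]
In this section we prove the main results, assuming the following four propositions and Lemma \ref{LEM:ext} below.

\begin{proposition}\label{PROP:UI}
The integral defining $R$ converges in $L^2(\mu_s)$, $e^{-R}$ is integrable, and $D_K\to D:=Z^{-1}e^{-R}$ in $L^1(\mu_s)$. Moreover, the measures $\rho^K$ are $1$-regular, uniformly in $K$.
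\end{proposition}

\begin{proposition}\label{PROP:time}
Let $\s<s-\frac12$ and $T>0$. There is $\alpha>0$ such that, for every $m$,
\[
\sup_K\E_{\rho^K}\|\Phi_tq\|_{C_t^\alpha([-T,T];H^\s)}^m<\infty .
\]
\end{proposition}

\begin{proposition}\label{PROP:app}
For all $t\in\R$ and $\eps>0$,
\[
\lim_{\ka\to\infty}\sup_K\rho^K\big(\|\Phi_tq-\Phi_t^\ka q\|_{H^{-3}}>\eps\big)=0 .
\]
\end{proposition}

\begin{proposition}\label{PROP:stab}
Let $T>0$. There are sets $\mathcal G_\ka\subset H_0^{-2/3}$ and constants $\delta_\ka,C_\ka>0$ such that $\sup_K\rho^K(\mathcal G_\ka^c)\to0$ as $\ka\to\infty$, and
\[
\sup_{|t|\le T}\|\Phi_t^\ka q-\Phi_t^\ka\wt q\|_{H^{-3}}\le C_\ka\,d(q,\wt q)
\]
whenever $q\in\mathcal G_\ka$, $\wt q\in H_0^{-2/3}$ and $d(q,\wt q)\le\delta_\ka$.
\end{proposition}

\subsection{Construction of the flow}
For every Borel set $A$ and $\eta>0$,
\begin{equation}\label{contig}
\mu_s(q^K\in A)\le\mu_s(D_K<\eta)+\eta^{-1}\rho^K(A).
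\end{equation}
Since $D_K\to D>0$, events of small $\rho^K$-measure have small probability for $q^K$ when $K$ is large. Fix $t$ and write
\[
\Phi_tq^K-\Phi_tq^{K'}=(\Phi_t-\Phi_t^\ka)q^K+(\Phi_t^\ka q^K-\Phi_t^\ka q^{K'})+(\Phi_t^\ka-\Phi_t)q^{K'} .
\]
By Proposition \ref{PROP:app} and \eqref{contig}, we can choose $\ka$ so that, for all large $K$ and $K'$, the first and last terms are small in $H^{-3}$ with probability close to one. By Proposition \ref{PROP:stab}, we may also arrange that $q^K\in\mathcal G_\ka$ with probability close to one. For this fixed $\ka$, the middle term is then small for large $K$ and $K'$, because $d(q^K,q^{K'})\to0$ in probability (Lemma \ref{LEM:ext}). Hence $\Phi_tq^K$ is Cauchy in probability in $H^{-3}$.

By Proposition \ref{PROP:time} and \eqref{contig}, the paths $t\mapsto\Phi_tq^K$ are bounded in probability in $C^\alpha([-T,T];H^{\s_1})$ as $K\to\infty$, where $\s<\s_1<s-\frac12$. By interpolation they are Cauchy in probability in $C([-T,T];H^\s)$. We call the limit $S_tq$. This proves Theorem \ref{THM:1}(i), and clearly $S_0q=q$.

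The same argument with $\Phi_t^\ka(\pi_Nq)$ in place of $\Phi^\ka_tq^{K'}$ proves Proposition \ref{PROP:char}(ii), since $d(q^K,\pi_Nq)\to0$ in probability as $K,N\to\infty$.

\subsection{Invariance and the group property}
Write $\E=\E_{\mu_s}$. For $F$ bounded and continuous on $H^\s$,
\[
\E[F(S_tq)D]=\lim_{K\to\infty}\E[F(\Phi_tq^K)D_K]=\lim_{K\to\infty}\E[F(q^K)D_K]=\E[F(q)D].
\]
So $\rho_s$ is invariant. It is equivalent to $\mu_s$, which proves Theorem \ref{THM:1}(ii).

Next, let $F_K$ and $F$ be measurable maps into $H^{-3}$ such that $F_K(q^K)\to F(q)$ in probability. We claim that, for every $\tau$,
\begin{equation}\label{transfer}
F_K(\Phi_\tau q^K)\to F(S_\tau q)\quad\text{in probability.}
\end{equation}
Write $|\cdot|_*=\min(1,\|\cdot\|_{H^{-3}})$. Given $\eps>0$, choose a continuous map $G:H^\s\to H^{-3}$ with $\E_{\rho_s}|F-G|_*<\eps$. By the invariance of $\rho^K$,
\[
\E\big[D_K|F_K-G|_*(\Phi_\tau q^K)\big]=\E\big[D_K|F_K-G|_*(q^K)\big]\longrightarrow\E_{\rho_s}|F-G|_*<\eps .
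\]
Also $G(\Phi_\tau q^K)\to G(S_\tau q)$ in probability, and $\E_{\rho_s}|F-G|_*(S_\tau q)<\eps$ by the invariance of $\rho_s$. This proves \eqref{transfer}.

Taking $F_K=\Phi_t$ and $F=S_t$ gives Theorem \ref{THM:1}(iii). Since $d\mu_s=Ze^Rd\rho_s$, we obtain $d(S_t)_*\mu_s=Ze^{R\circ S_{-t}}d\rho_s$. This is \eqref{density}, and Theorem \ref{THM:2} is proved.

Finally, by Lemma \ref{LEM:ext} we may apply \eqref{transfer} to $h_\ka$ and to $\dx\K_\ka$. Their $H^{-3}$-norms have second moments under $\rho^K$ that are bounded uniformly in $K$, by Lemmas \ref{LEM:crude} and \ref{LEM:mom}. We can therefore pass to the limit in \eqref{heq}, which proves Proposition \ref{PROP:char}(i).

\section{Estimates on the Gardner transform}\label{SEC:G}

\subsection{Deterministic estimates}
In this subsection $q\in H_0^{-2/3}$ and $\ka\ge1$. For $k=\pm\ka$, equation \eqref{Gardner} reads
\begin{equation}\label{yeq}
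y_k=-(\dx+k)^{-1}\big[\Pi(p_k^2)+\Pi(2p_ky_k+y_k^2)\big].
\end{equation}

\begin{lemma}\label{LEM:small}
There is $c_0>0$ such that, if $\N:=\N_\ka(q)\le c_0$, then
\begin{gather*}
\|\ell_\ka\|_{\frac34,\ka}+\|f_\ka\|_{\frac34,\ka}\les\N,\qquad
\ka^{-1}\|y_{\pm\ka}\|_{\frac12,\ka}+\|f_\ka-\ell_\ka\|_{\frac34,\ka}\les\N^2,\\
\|r_\ka-1+f_\ka-\Pi(f_\ka^2)\|_{\frac34,\ka}\les\N^3 .
\end{gather*}
On this set, $r_\ka$ is a Lipschitz function of $(\ka^{-1}p_\ka,\ka^{-2}\Pi(p_\ka^2))$, uniformly in $\ka$, from the norms $\|\cdot\|_{-\frac14,\ka}$ and $\|\cdot\|_{-\frac12,\ka}$ to the norm $\|\cdot\|_{\frac12,\ka}$.
\end{lemma}

\begin{proof}
Since $\ell_\ka=2(\ka-\dx)^{-1}p_\ka$, the bound on $\ell_\ka$ follows from \eqref{B2}. As $p_{-\ka}=p_\ka-\ka\ell_\ka$, \eqref{B1} shows that $(p_{-\ka},\Pi(p_{-\ka}^2))$ is a Lipschitz function of $(p_\ka,\Pi(p_\ka^2))$ and obeys the same bounds up to a constant.

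By \eqref{B1} and \eqref{B2}, the right-hand side of \eqref{yeq} is a contraction on the ball $\|y\|_{\frac12,\ka}\le C\ka\N^2$ of mean-zero functions when $c_0$ is small. Its fixed point is $y_k$, by the uniqueness in Lemma \ref{LEM:G}, and it is Lipschitz in the data.

Hence $\zeta:=f_\ka-\ell_\ka=(y_\ka-y_{-\ka})/\ka$ satisfies $\|\zeta\|_{\frac12,\ka}\les\N^2$. By \eqref{ids}, $\zeta'=-2y_\ka^\sharp-2u_\ka f_\ka$. Thus $\|\zeta'\|_{-\frac14,\ka}\les\ka\N^2$, and so $\|\zeta\|_{\frac34,\ka}\les\N^2$. The statements on $r_\ka$ follow by expanding $(1+f_\ka)^{-1}/\int(1+f_\ka)^{-1}$ and using $\int f_\ka=0$.
\end{proof}

Without smallness we only need polynomial bounds.

\begin{lemma}\label{LEM:crude}
There is $C$ such that
\[
\|y_{\pm\ka}\|_{\frac12}+\|u_\ka\|_{-\frac14}+\|\Pi(u_\ka^2)\|_{-\frac12}+\|h_\ka\|_{\frac34}+\|r_\ka\|_{\frac34}+|U_\ka|+\|\K_\ka\|_{-\frac54}\les(\ka+M(q))^C .
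\]
\end{lemma}

\begin{proof}
Write $M=M(q)$. For $|k|\ge1$,
\begin{equation}\label{pk}
p_k=p_1+(1-k)(\dx+k)^{-1}p_1 .
\end{equation}
By \eqref{B1} and \eqref{B2}, $\|p_k-p_1\|_{\frac34}\les|k|M$ and $\|\Pi(p_k^2)\|_{-\frac12}\les k^2M^2$. For $\ld\ge1$, \eqref{B2} and \eqref{B3} give $\|p_1\|_{-\frac14,\ld}+\|p_\ld-p_1\|_{\frac34,\ld}\les\ld^{1/4}M$ and $\|\Pi(p_1^2)\|_{-\frac12,\ld}\les\ld^{1/2}M^2$. Hence $\N_\ld\les\ld^{-3/4}M$.

Choose $\ld\sim\ka+M^{4/3}$ with $\ld>\ka$ and $\N_\ld\le c_0$. For $k=\pm\ka$, Lemmas \ref{LEM:G}(iv) and \ref{LEM:small} give
\[
0\le v_\ld-v_k\le\ld h_\ld\les\ld .
\]
Since $y_k=(v_k-v_\ld)+\frac{\ld-k}2+y_\ld+(p_\ld-p_k)$, we get $\|y_k\|_{L^\infty}\les\ld(1+M)$. By \eqref{yeq},
\[
\|y_k\|_{\frac12}\les\|\Pi(p_k^2)\|_{-\frac12}+\|p_k\|_{-\frac14}\|y_k\|_{\frac13}+\|y_k\|_{L^\infty}^2 .
\]
We have $\|y_k\|_{\frac13}\les\|y_k\|_{L^\infty}^{1/3}\|y_k\|_{\frac12}^{2/3}$, so Young's inequality gives a polynomial bound on $\|y_k\|_{\frac12}$.

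It follows that $u_\ka-p_1$ and $h_\ka$ are polynomially bounded in $\CC^{1/2}$. This controls $u_\ka$, $\Pi(u_\ka^2)$ and $U_\ka=\int(2p_\ka y_\ka+y_\ka^2)$. By \eqref{ids} it controls $\|h_\ka\|_{\frac34}$, and then $\K_\ka$.

Finally, $\log r_\ka$ has H\"older seminorm of order $\frac34$ at most $A\sim\|u_\ka\|_{-\frac14}$. Since $\int r_\ka=1$, this forces $\|r_\ka\|_{L^\infty}\les(1+A)^{4/3}$. Hence $\|r_\ka\|_{\frac34}\les(1+A)^{7/3}$.
\end{proof}

\begin{lemma}\label{LEM:cont}
Let $(q_j)\subset H_0^{-2/3}$ be a Cauchy sequence for $d$. Then $h_\ka(q_j)$, $U_\ka(q_j)$ and $\K_\ka(q_j)$ converge in $\CC^{3/4}$, $\R$ and $\CC^{-5/4}$, respectively. The limits depend only on the limit of $(p_1,\Pi(p_1^2))$.
\end{lemma}

\begin{proof}
Let $k=\pm\ka$. By \eqref{pk}, $(p_k,\Pi(p_k^2))$ converges to some pair $(p,\mathcal P)$ in $\CC^{-1/4}\times\CC^{-1/2}$. By Lemma \ref{LEM:crude}, $y_k(q_j)$ is precompact in $\CC^{1/3}$. Every limit point has mean zero and solves
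\[
y'+ky+\mathcal P+\Pi(2py+y^2)=0 .
\]
The difference $z\in\CC^{1/3}$ of two such solutions satisfies $z'+bz=\text{const}$, with $b\in\CC^{-1/4}$. The proof of \eqref{uniq} still applies, because $e^B$ is locally in $\CC^{3/4}$ and the products in $(e^Bz)'=e^B(z'+bz)$ are defined by \eqref{B1}. So $y_k(q_j)$ converges in $\CC^{1/3}$, and then in $\CC^{1/2}$ by \eqref{yeq}. The rest follows from the formulas used in the previous proof.
\end{proof}

\subsection{Probabilistic estimates}
\begin{lemma}\label{LEM:prod}
Let $\nu$ be $\ka$-regular. Let $A_1,A_2$ be Fourier multipliers such that $A_jq\in L^2$ almost surely and
\[
|A_j(n)|(\ka+|n|)^{-s}\le b_j\jb n^{-\frac14-\ta}.
\]
Then
\[
\big\|\|A_1q\|_{-\frac14}\big\|_{L^m(\nu)}\les b_1,\qquad
\big\|\|\Pi(A_1q\cdot A_2q)\|_{-\frac12}\big\|_{L^m(\nu)}\les b_1b_2 .
\]
\end{lemma}

\begin{proof}
Let $P_L$ be the Littlewood--Paley projector at dyadic frequency $L$. Since $0<\ta<\frac14$,
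\[
\sum_n\jb n^{-\frac12-2\ta}\jb{j-n}^{-\frac12-2\ta}\les\jb j^{-4\ta}.
\]
Hence \eqref{L}, \eqref{Q} and Fatou's lemma give, for each $x$,
\[
\|P_LA_1q(x)\|_{L^m(\nu)}\les b_1L^{\frac14-\ta},\qquad
\|P_L\Pi(A_1q\cdot A_2q)(x)\|_{L^m(\nu)}\les b_1b_2L^{\frac12-2\ta}.
\]
We may assume $m>1/\ta$. We use Bernstein's inequality $\|P_Lf\|_{L^\infty}\les L^{1/m}\|P_Lf\|_{L^m}$ and sum over $L$.
\end{proof}

\begin{lemma}\label{LEM:ext}
Under $\mu_s$, $d(q^K,q^{K'})$ and $d(q^K,\pi_Nq)$ tend to zero in probability as $K,K',N\to\infty$. Consequently, for $F\in\{h_\ka,U_\ka,\K_\ka\}$, the sequences $F(q^K)$ and $F(\pi_Nq)$ converge in probability to a common limit $F(q)$.
\end{lemma}

\begin{proof}
Let $\chi$ and $\wt\chi$ be two of these multipliers. Apply Lemma \ref{LEM:prod} with $A_1=(\chi-\wt\chi)/(1+in)$ and $A_2=(\chi+\wt\chi)/(1+in)$. We may take $b_2\sim1$ and $b_1\sim\sup_n\jb n^{-3\ta}|\chi(n)-\wt\chi(n)|$, which tends to zero. The second claim follows from Lemma \ref{LEM:cont} by passing to almost surely convergent subsequences.
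\end{proof}

We collect the error terms that will appear in Section \ref{SEC:flow} in the quantity
\begin{align*}
\mathcal Z_\ka:={}&\|p_\ka^\sharp\|_{-\frac14}+\|y_\ka\|_{\frac12}+\|y_{-\ka}\|_{\frac12}+|U_\ka|+\|\Pi(u_\ka^2)\|_{-\frac12}\\
&+\ka^2\|\Pi(f_\ka^2)\|_{-\frac12}+\ka^2\|r_\ka-1+f_\ka-\Pi(f_\ka^2)\|_{L^\infty}.
\end{align*}

\begin{lemma}\label{LEM:mom}
Let $\nu$ be a $\ka$-regular measure on $H_0^{-2/3}$. Then, in $L^m(\nu)$,
\begin{gather*}
M\les\ka,\qquad\N_\ka\les\ka^{-\frac34-3\ta},\qquad\mathcal Z_\ka\les\ka^{-3\ta},\\
\|r_\ka-1\|_{L^\infty}\les\ka^{-\frac34},\qquad\|r_\ka-1+\ell_\ka\|_{\frac34,\ka}\les\ka^{-\frac32-6\ta}.
\end{gather*}
\end{lemma}

\begin{proof}
The bound on $M$ is Lemma \ref{LEM:prod} with $b_j\sim\ka^{|s|}$. The multipliers defining $p_\ka$, $p_\ka^\sharp$ and $\ka\ell_\ka$ are $O((\ka+|n|)^{-1})$, and
\[
(\ka+|n|)^{-1-s}\le\ka^{-3\ta}\jb n^{-\frac14-\ta}.
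\]
So Lemma \ref{LEM:prod} applies to them with $b_j\sim\ka^{-3\ta}$. Together with \eqref{B3}, this gives the bound on $\N_\ka$.

In particular, $\nu(\N_\ka>c_0)\les_j\ka^{-j}$ for every $j$. By Lemma \ref{LEM:crude} and H\"older's inequality, this event contributes $O(\ka^{-j})$ to each of the remaining quantities.

On $\{\N_\ka\le c_0\}$, the two bounds on $r_\ka$ follow from Lemma \ref{LEM:small}. That lemma and \eqref{B3} also give $\|y_{\pm\ka}\|_{\frac12}\les\ka^{3/2}\N_\ka^2$, which is $O(\ka^{-6\ta})$ in $L^m$. The terms $U_\ka=\int(2p_\ka y_\ka+y_\ka^2)$ and $\Pi(u_\ka^2)=\Pi((p_\ka^\sharp+y_\ka^\sharp)^2)$ are then handled by \eqref{B1} and Lemma \ref{LEM:prod}. Finally, $\ka^2f_\ka^2-(\ka\ell_\ka)^2$ and $\ka^2(r_\ka-1+f_\ka-\Pi(f_\ka^2))$ are $O(\ka^2\N_\ka^3)$ in $L^\infty$. In $L^m(\nu)$, this is $O(\ka^{-\frac14-9\ta})$.
\end{proof}

\section{Uniform integrability of the Radon--Nikodym derivative}\label{SEC:UI}

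In this section we prove Proposition \ref{PROP:UI}. For $1\le\ka\le K$, let
\[
a_{\ka,K}(n):=\int_\ka^K\frac{\beta(k)}{n^2+k^2}\,dk+c_K,\qquad
d\nu_{\ka,K}:=Z_{\ka,K}^{-1}\exp\Big(-\frac12\int_1^\ka\beta(k)\Ld_k\,dk\Big)d\gamma_{a_{\ka,K}} .
\]
Then $\nu_{1,K}=\mu^K$ and $\nu_{K,K}=\rho^K$. By \eqref{U},
\begin{equation}\label{nudens}
\frac{d\nu_{\ka,K}}{d\mu^K}\ \text{ is proportional to }\ e^{-R_\ka},\qquad R_\ka:=\frac12\int_1^\ka\beta(k)U_k\,dk .
\end{equation}
Since $\beta(k)\gtrsim k^{2s+1}$,
\begin{equation}\label{alow}
a_{\ka,K}(n)\ge\int_\ka^\infty\frac{\beta(k)}{n^2+k^2}\,dk\gtrsim(\ka+|n|)^{2s}.
\end{equation}

\subsection{The variance estimate}
\begin{lemma}\label{LEM:var}
Let $1\le\ka\le K$, and let $\nu$ be either $\nu_{\ka,K}$ or $\mu^K$. Then $\nu$ is $\ka$-regular, uniformly in $\ka$ and $K$, and
\[
\Var_\nu(U_\ka)^{\frac12}\les\ka^{-s-\frac32-6\ta}.
\]
In particular, $\beta(\ka)\Var_\nu(U_\ka)^{1/2}\les\ka^{-5/4}$ for $\ka\ge2$.
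\end{lemma}

\begin{proof}
By Lemma \ref{LEM:G}(iii) and \eqref{alow}, Lemma \ref{LEM:LC}(i) holds for $\nu$ with $a(n)^{-1}\les\s_n^2$, where $\s_n=(\ka+|n|)^{-s}$. The measure $\nu$ is translation invariant, so the sums in \eqref{L} and \eqref{Q} have mean zero. Thus \eqref{L} follows at once. For \eqref{Q} we may take $c$ symmetric and supported on $n_1+n_2\neq0$. Lemma \ref{LEM:LC}(i) and Minkowski's inequality bound the left-hand side by a multiple of
\[
\sum_{n_1}\s_{n_1}^2\Big\|\sum_{n_2}c_{n_1n_2}\ft q(n_2)\Big\|_{L^m(\nu)}^2,
\]
and we apply \eqref{L}. So $\nu$ is $\ka$-regular.

By Lemma \ref{LEM:G}(iii), $\nabla U_\ka=-(r_\ka-1+\ell_\ka)$. Since $0<-s<\frac34$, every function $g$ satisfies
\[
\sum_n(\ka+|n|)^{-2s}|\ft g(n)|^2\les\ka^{-2s}\|g\|_{\frac34,\ka}^2 .
\]
The variance bound now follows from Lemmas \ref{LEM:LC}(i) and \ref{LEM:mom}. For the last claim, $\beta(\ka)\les\ka^{2s+1}$ when $\ka\ge2$, and $s-\frac12-6\ta=-\frac54-2\ta$.
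\end{proof}

\subsection{Proof of Proposition \ref{PROP:UI}}
Let $D_{\ka,K}(q):=\frac{d\nu_{\ka,K}}{d\mu^K}(q^K)$, so that $D_{K,K}=D_K$.

\medskip
\noindent\emph{Step 1: the family $(D_K)$ is uniformly integrable.}
For fixed $K$, the density of $\nu_{\ka,K}$ with respect to $\gamma_{c_K}$ is bounded, and $U_\ka$ grows polynomially on $H_0^{-1}$. We may therefore differentiate in $\ka$:
\[
\partial_\ka D_{\ka,K}=-\tfrac12\beta(\ka)\big(U_\ka(q^K)-\E_{\nu_{\ka,K}}U_\ka\big)D_{\ka,K}.
\]
By Lemma \ref{LEM:var}, for $2\le\ka\le K$,
\begin{equation}\label{TV}
\|D_K-D_{\ka,K}\|_{L^1(\mu_s)}\le\frac12\int_\ka^K\beta(k)\Var_{\nu_{k,K}}(U_k)^{\frac12}\,dk\les\ka^{-\frac14}.
\end{equation}
Let $H$ denote relative entropy. By \eqref{nudens},
\[
H(\nu_{\ka,K}|\mu^K)+H(\mu^K|\nu_{\ka,K})=\E_{\mu^K}R_\ka-\E_{\nu_{\ka,K}}R_\ka .
\]
Both entropies are nonnegative. Both measures are $\ka$-regular, so Lemmas \ref{LEM:crude} and \ref{LEM:mom} bound the right-hand side by $C\ka^C$. Thus
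\[
\E[D_{\ka,K}\log D_{\ka,K}]\les\ka^C\qquad\text{uniformly in }K\ge\ka .
\]
Hence, for every $\ka\ge2$, each $D_K$ is within $O(\ka^{-1/4})$ in $L^1$ of the uniformly integrable family $(D_{\min(\ka,K),K})_K$. This proves Step 1.

\medskip
\noindent\emph{Step 2: convergence.}
For each $k$, $U_k(q^K)\to U_k(q)$ in probability by Lemma \ref{LEM:ext}. All moments are bounded uniformly in $K$, so the convergence holds in $L^2(\mu_s)$. Lemma \ref{LEM:var} with $\nu=\mu^K$ bounds $\beta(k)\Var(U_k(q^K))^{1/2}$, for $k\le K$, by an integrable function of $k$ that does not depend on $K$. By dominated convergence, the integral defining $R$ converges in $L^2(\mu_s)$, and
\[
X_K:=R_K(q^K)-\E R_K(q^K)\longrightarrow R\quad\text{in }L^2(\mu_s).
\]
We have $D_K=e^{-X_K}/z_K$, where $z_K=\E e^{-X_K}\ge1$ by Jensen's inequality. If $z_K\to\infty$ along a subsequence, then $D_K\to0$ in probability along it. This contradicts Step 1, because $\E D_K=1$. So $z_K$ is bounded, and $e^{-X_K}$ is uniformly integrable. Therefore $e^{-X_K}\to e^{-R}$ and $D_K\to D$ in $L^1(\mu_s)$.

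\medskip
\noindent\emph{Step 3: moments under $\rho^K$.}
By Step 1 there is $A$, independent of $K$, such that $\mu^K(B)\le A^{-2}$ implies $\rho^K(B)\le\frac12$. Let $P$ be one of the polynomials in Definition \ref{DEF:reg}. Chebyshev's inequality gives
\[
\rho^K\big(|P|\le A\|P\|_{L^2(\mu^K)}\big)\ge\tfrac12 .
\]
The exponent in \eqref{rhoK} is concave, so Lemma \ref{LEM:LC}(ii) gives $\|P\|_{L^m(\rho^K)}\les\|P\|_{L^2(\mu^K)}$. Since $\mu^K$ is $1$-regular, so is $\rho^K$. \qed

\section{Estimates on the flows}\label{SEC:flow}

In this section, all moments are taken with respect to $\rho^K$, and all bounds are uniform in $K$. By Proposition \ref{PROP:UI}, Lemma \ref{LEM:mom} applies for every $\ka\ge1$, and $M$ has bounded moments. By \eqref{ids},
\begin{equation}\label{qid}
q=\tfrac12\ka^2f_\ka+u_\ka'+\Pi(u_\ka^2)+\tfrac14\ka^2\Pi(f_\ka^2).
\end{equation}
So $q$ can be recovered from $h_\ka$ up to a small error:
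\begin{equation}\label{recover}
\big\|\|q-\tfrac12\ka^2(h_\ka-1)\|_{H^{-3}}\big\|_{L^m}\les\|\mathcal Z_\ka\|_{L^m}\les\ka^{-3\ta}.
\end{equation}

\subsection{Proof of Proposition \ref{PROP:time}}
By \eqref{heq}, \eqref{recover}, Lemma \ref{LEM:crude} and the invariance of $\rho^K$,
\[
\big\|\|\Phi_tq-\Phi_{t'}q\|_{H^{-3}}\big\|_{L^m}\les\ka^{-3\ta}+|t-t'|\ka^{C}
\]
for all $\ka\ge1$, with $C$ independent of $m$. For $|t-t'|\le1$, we choose $\ka=|t-t'|^{-1/(C+3\ta)}$ and obtain a positive power of $|t-t'|$.

We may assume $\s>-3$. If $\s<\s_1<s-\frac12$, then \eqref{L} bounds the moments of $\|\Phi_tq\|_{H^{\s_1}}$. By interpolation,
\[
\big\|\|\Phi_tq-\Phi_{t'}q\|_{H^\s}\big\|_{L^m}\les|t-t'|^{2\alpha}
\]
for some $\alpha>0$ independent of $m$. The paths are continuous in $H^{-1}$, so Kolmogorov's criterion gives the claim. \qed

\subsection{Proof of Proposition \ref{PROP:app}}
Fix $\vk\ge1$ and let $\ka>\vk$. Implicit constants may now depend on $\vk$. Put
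\[
\Sigma:=\sum_{n\ne0}\frac{|\ft q(n)|^2}{(n^2+\ka^2)(n^2+\vk^2)}.
\]
By \eqref{L} and $s>-\frac34$, we have $\|\Sigma\|_{L^m}\les\ka^{-3/2}$. The quantity $e$ in \eqref{phi} satisfies
\[
\tfrac14\ka^2e=U_\ka-U_\vk-\tfrac14\vk^2-(\ka^2-\vk^2)\Sigma,
\]
so $\E|e|\les\ka^{-3/2}$. Hence the event
\[
\Omega_\ka:=\{|e|\le\ka^{-4/3}\}
\]
has probability $1-O(\ka^{-1/6})$. It is invariant under both flows, because $e$ is conserved.

We insert \eqref{qid} into \eqref{phi} and use $u_\ka'h_\vk=(u_\ka h_\vk)'+2u_\ka u_\vk h_\vk$. This gives
\[
\varphi\,h_\vk=2(u_\ka h_\vk)'+h_\vk\,(B_1+B_2+B_3),
\]
where
\begin{align*}
B_1&:=4(u_\ka u_\vk-\Ld_\ka),\\
B_2&:=2\Pi(u_\ka^2)+\tfrac32\ka^2\Pi(f_\ka^2)+\ka^2\big(r_\ka-1+f_\ka-\Pi(f_\ka^2)\big),\\
B_3&:=\ka^2\,\frac{e^2-e(r_\ka-1)}{1+e}.
\end{align*}
We have $\|u_\ka\|_{-\frac14}+\|B_2\|_{-\frac12}\les\mathcal Z_\ka$. On $\Omega_\ka$, for large $\ka$,
\[
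\|B_3\|_{L^\infty}\les\ka^{-\frac23}+\ka^{\frac23}\|r_\ka-1\|_{L^\infty},
\]
which is $O(\ka^{-1/12})$ in $L^m$ by Lemma \ref{LEM:mom}.

The two terms in $B_1$ both diverge as $K\to\infty$ when $s\le-\frac12$, but the divergences cancel. Indeed, $\int p_\ka^\sharp p_\vk^\sharp-\int p_\ka^2=-\vk^2\Sigma$, and therefore
\[
\tfrac14B_1=\Pi(p_\ka^\sharp p_\vk^\sharp)-\vk^2\Sigma-U_\ka+p_\ka^\sharp y_\vk^\sharp+y_\ka^\sharp u_\vk .
\]
For the first term we use Lemma \ref{LEM:prod} with $b_1\sim\ka^{-3\ta}$ and $b_2\sim1$. The last three terms are bounded in $\CC^{-1/4}$ by a multiple of $\mathcal Z_\ka(1+M)^C$, by \eqref{B1} and Lemma \ref{LEM:crude}.

Since $\|h_\vk\|_{\frac34}$ has bounded moments, \eqref{B1} now gives
\[
\lim_{\ka\to\infty}\sup_K\E_{\rho^K}\big[\mathbf 1_{\Omega_\ka}\|\varphi\,h_\vk\|_{-\frac54}\big]=0 .
\]
Both flows preserve $\rho^K$ and $\Omega_\ka$. By \eqref{diff}, it follows that $h_\vk(\Phi_tq)-h_\vk(\Phi_t^\ka q)\to0$ in $H^{-3}$, in probability and uniformly in $K$.

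Finally, $\Phi_tq$ and $\Phi_t^\ka q$ both have law $\rho^K$. We apply \eqref{recover} to each of them with the parameter $\vk$; the constant there does not depend on $\vk$. This yields
\[
\limsup_{\ka\to\infty}\sup_K\rho^K\big(\|\Phi_tq-\Phi_t^\ka q\|_{H^{-3}}>\eps\big)\le C\eps^{-1}\vk^{-3\ta},
\]
with $C$ independent of $\vk$. We conclude by letting $\vk\to\infty$. \qed

\subsection{Proof of Proposition \ref{PROP:stab}}
Write $\mathbf p=(p,\mathcal P)=(p_\ka,\Pi(p_\ka^2))$, and set
\[
|\mathbf p|:=\ka^{-1}\|p\|_{-\frac14,\ka}+\ka^{-2}\|\mathcal P\|_{-\frac12,\ka}.
\]
Choose $c_1>0$ so that $|\mathbf p|\le c_1$ implies $\N_\ka\le c_0$. Translations preserve all these norms, so we may drop the term $\ka^2q'$ from \eqref{Hk}. The evolution is then
\[
\dt p=b,\qquad\dt\mathcal P=2\Pi(pb),\qquad b:=\tfrac12\ka^4\dx(\dx+\ka)^{-1}r_\ka .
\]
By Lemma \ref{LEM:small}, \eqref{B1} and \eqref{B2}, on the set $|\mathbf p|\le c_1$ the right-hand side is bounded by $C\ka^3$ and is $C\ka^3$-Lipschitz for the norm $|\cdot|$.

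Let $\tau=c\ka^{-3}$ with $c>0$ small, and define
\[
\mathcal G_\ka:=\big\{q\in H_0^{-2/3}:\ |\mathbf p(\Phi_{j\tau}^\ka q)|\le\tfrac14c_1\text{ for all }j\in\Z\text{ with }|j|\tau\le T\big\}.
\]
By the invariance of $\rho^K$ and Lemma \ref{LEM:mom}, $\rho^K(\mathcal G_\ka^c)\les(1+T\ka^3)\ka^{-3m/4}$. This tends to zero when $m>4$.

If $q\in\mathcal G_\ka$, the bound on the vector field shows that $|\mathbf p(\Phi_t^\ka q)|\le\frac12c_1$ for all $|t|\le T$. By \eqref{pk}, $|\mathbf p(q)-\mathbf p(\wt q)|\les_\ka d(q,\wt q)$ when $d(q,\wt q)\le1$. If $d(q,\wt q)$ is small enough, depending on $\ka$ and $T$, Gronwall's inequality keeps the trajectory of $\wt q$ in the set $|\mathbf p|\le c_1$ and gives
\[
|\mathbf p(\Phi_t^\ka q)-\mathbf p(\Phi_t^\ka\wt q)|\les_\ka e^{C\ka^3T}d(q,\wt q),\qquad|t|\le T .
\]
Since $q=(\dx+\ka)p$, the proposition follows. \qed

\end{document}
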